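\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}_V}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title[Blaschke--Santal\'o conjectures for log-concave measures]{On the Blaschke--Santal\'o conjectures for log-concave measures and for many bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 52A40}

\begin{abstract}
We prove the conjecture of Cordero-Erausquin that
$\mu(K)\mu(K^\circ)\leq\mu(B_2^n)^2$
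for every even log-concave measure $\mu$ and every symmetric convex body $K$ in $\R^n$. For a pair of polar bodies, this is stronger than the Log-Brunn-Minkowski inequality with equal weights.

We also prove the Blaschke--Santal\'o inequality for many even functions conjectured by Kolesnikov and Werner, for every non-increasing profile, and we show that it holds for every even log-concave measure.

Both results follow from one functional inequality. Optimal transport reduces it to a sharp bound for the weighted volume of a symmetric spacelike graph in a pseudo-Euclidean space. We obtain this bound from a weighted mean curvature flow and a Bochner-type inequality.
\end{abstract}
\maketitle

\section{Introduction}

A Borel measure $\mu$ on $\R^n$, finite on compact sets, is log-concave when
\begin{equation}\label{lc}
\mu(\lambda K+(1-\lambda)L)\geq\mu(K)^\lambda\mu(L)^{1-\lambda}
\end{equation}
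for all compact $K,L$ and $\lambda\in(0,1)$. By a theorem of Borell \cite{Bor}, these are the measures which have a log-concave density on an affine subspace. We write $|\cdot|$ for volume, $B_2^n$ for the Euclidean unit ball and $h_K$ for the support function of $K$. A set $K$ is symmetric if $K=-K$.

For even measures and symmetric convex bodies, one hopes to replace the arithmetic mean in (\ref{lc}) by a geometric one. B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ} proposed the body
$$\tfrac12K+_0\tfrac12L=\big\{x:\ \langle x,\theta\rangle\leq\sqrt{h_K(\theta)h_L(\theta)}\ \text{ for all }\theta\big\}.$$
Saroglou \cite{Sar} showed that their Log-Brunn-Minkowski conjecture for volume implies
\begin{equation}\label{logbm}
\mu(K)\mu(L)\leq\mu\big(\tfrac12K+_0\tfrac12L\big)^2
\end{equation}
for all even log-concave $\mu$. Hosle, Kolesnikov and Livshyts \cite{HKL} showed that it implies a two-parameter family of inequalities, which contains the $L_p$ and the dimensional Brunn-Minkowski conjectures. A proof of the Log-Brunn-Minkowski conjecture has recently appeared in \cite{OAI}, and Liu, Sun and Xiong \cite{LSX} extended it to centered bodies.

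There is one pair of bodies whose geometric mean ought to be known in advance: a body $K$ and its polar $K^\circ=\{y:\langle x,y\rangle\leq1\ \forall x\in K\}$. The Blaschke--Santal\'o inequality $|K||K^\circ|\leq|B_2^n|^2$ suggests that this mean is $B_2^n$. The corresponding problem for measures goes back to a 2002 paper of Cordero-Erausquin \cite{CE}; see also \cite{Kl}.

\begin{conjecture}[Cordero-Erausquin]\label{conj-ce}
For every even log-concave measure $\mu$ and every symmetric convex body $K$ in $\R^n$,
\begin{equation}\label{ce}
\mu(K)\mu(K^\circ)\leq\mu(B_2^n)^2.
\end{equation}
In particular, $|K\cap C|\,|K^\circ\cap C|\leq|B_2^n\cap C|^2$ for every symmetric convex body $C$.
\end{conjecture}

This asks for more than (\ref{logbm}) gives. Since $h_Kh_{K^\circ}\geq1$ on the unit sphere, the body $\frac12K+_0\frac12K^\circ$ contains $B_2^n$, and the inclusion is strict unless $K$ is a Euclidean ball.

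Cordero-Erausquin \cite{CE} obtained a version of (\ref{ce}) in $\mathbb C^n$ by complex interpolation. The unconditional case and the case of rotation invariant measures are known; see Fradelizi and Meyer \cite{FM}. Klartag \cite{Kl} proved the analogue for the Legendre transform, which gives the inequality for $K\cap C$ up to a factor $2^n$. The case when $K$ is an ellipsoid is contained in the work of Cordero-Erausquin and Rotem \cite{CR}. Our first result settles the general case.

\begin{theorem}\label{thm-ce}
Conjecture \ref{conj-ce} is true in every dimension. If $\mu$ has density $e^{-V}$ with $V:\R^n\to\R$ strictly convex, then equality holds in (\ref{ce}) only for $K=B_2^n$.
\end{theorem}

\medskip

Another extension of the Blaschke--Santal\'o inequality was proposed by Kolesnikov and Werner \cite{KW}. For $k\geq2$ and $x_1,\dots,x_k\in\R^n$, put
$$S(x_1,\dots,x_k)=\frac1{k(k-1)}\sum_{i\neq j}\langle x_i,x_j\rangle.$$

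\begin{conjecture}[Kolesnikov--Werner]\label{conj-kw}
Let $\rho$ be a positive non-increasing function. If even measurable functions $f_1,\dots,f_k\geq0$ on $\R^n$ satisfy $\prod_if_i(x_i)^{1/k}\leq\rho(S(x_1,\dots,x_k))$, then
$$\prod_{i=1}^k\Big(\int f_i\,dx\Big)^{1/k}\leq\int\rho(|z|^2)\,dz.$$
\end{conjecture}

For $k=2$ this is the functional inequality of Ball; see \cite{FM}. The unconditional case was proved in \cite{KW}. Kalantzopoulos and Saroglou \cite{KS} studied the formulation for convex bodies, which is the case $j=2$ of their $j$-Santal\'o conjecture. Nakamura and Tsuji \cite{NT2} proved the conjecture for exponential profiles $\rho$. To our knowledge, the case of a general profile was open for $k\geq3$.

Both conjectures are consequences of the following inequality, which is our main result. A function is called quasi-concave if its superlevel sets are convex.

\begin{theorem}\label{main}
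Let $k\geq2$, let $\rho:[0,\infty)\to[0,\infty)$ be non-increasing, and let $w:\R^n\to[0,\infty)$ be even and quasi-concave. Suppose that even measurable functions $f_1,\dots,f_k:\R^n\to[0,\infty)$ satisfy
\begin{equation}\label{hyp}
\prod_{i=1}^kf_i(x_i)^{1/k}\leq\rho\big(S(x_1,\dots,x_k)\big)\,w\Big(\frac{x_1+\dots+x_k}k\Big)
\end{equation}
whenever $S(x_1,\dots,x_k)\geq0$. Then
$$\prod_{i=1}^k\Big(\int_{\R^n}f_i\,dx\Big)^{1/k}\leq\int_{\R^n}\rho(|z|^2)\,w(z)\,dz.$$
\end{theorem}

For $\rho\equiv1$ this is a case of the Pr\'ekopa--Leindler inequality, and for $w\equiv1$ it is Conjecture \ref{conj-kw}. Using both factors, we get

\begin{corollary}\label{cor}
Let $\mu$ be an even log-concave measure on $\R^n$.
\begin{enumerate}
\item Conjecture \ref{conj-kw} is true, and it remains true when all the integrals are taken with respect to $\mu$.
\item If $K_1,\dots,K_k$ are symmetric convex bodies and $S\leq1$ on $K_1\times\dots\times K_k$, then
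$$\prod_{i=1}^k\mu(K_i)^{1/k}\leq\mu\Big(B_2^n\cap\frac{K_1+\dots+K_k}k\Big).$$
\item For every symmetric convex body $K$, every norm $\|\cdot\|$ on $\R^n$ and $0<s<n$,
$$\int_K\frac{dx}{\|x\|^s}\int_{K^\circ}\frac{dx}{\|x\|^s}\leq\Big(\int_{B_2^n}\frac{dx}{\|x\|^s}\Big)^2.$$
\end{enumerate}
\end{corollary}

We deduce Theorem \ref{main} from a statement about contractions.

\begin{theorem}\label{graph}
Let $\rho$ and $w$ be as in Theorem \ref{main}. For every $m\geq1$ and every odd $1$-Lipschitz map $u:\R^n\to\R^m$,
\begin{equation}\label{graph-ineq}
\int_{\R^n}\rho\big(|z|^2-|u|^2\big)\sqrt{\det(\Id-Du^TDu)}\;w(z)\,dz\leq\int_{\R^n}\rho(|z|^2)\,w(z)\,dz.
\end{equation}
\end{theorem}

The square root in (\ref{graph-ineq}) is the volume element of the graph of $u$ for the metric $|dz|^2-|du|^2$. Thus the flat graph has the largest weighted volume. For linear $u$, this follows from a theorem of Fefferman, Jodeit and Perlman \cite{FJP}.

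\medskip

To prove Theorem \ref{graph}, we move the graph by the gradient flow of its weighted volume. The key step is Proposition \ref{key}, which shows that an almost critical graph is almost flat. The Log-Brunn-Minkowski inequality is not used.

Several ideas come from earlier work. Optimal plans were viewed as spacelike graphs by Kim, McCann and Warren \cite{KMW} and, for many marginals, by Pass \cite{Pass}. The link between Conjecture \ref{conj-kw} and multi-marginal transport is in \cite{KW}. Nakamura and Tsuji \cite{NT1} proved the functional Blaschke--Santal\'o inequality by a heat flow. Lemma \ref{bochner} is a weighted form of a standard formula for spacelike graphs; see Li and Salavessa \cite{LS}. The way we integrate it is a nonlinear analogue of the argument of Xia and Xiong \cite{XX} for the first Steklov eigenvalue.

Section 2 contains the pointwise computations and Section 3 the integral inequality. The flow is constructed in Section 4. Theorem \ref{graph} is proved in Section 5 and Theorem \ref{main} in Section 6. Corollary \ref{cor} and Theorem \ref{thm-ce} are derived in Section 7.

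\section{Infinitesimal computations}

In Sections 2--4 we work with smooth weights. We fix functions $V$ and $c$ such that
\begin{itemize}
\item[(A)] $V:\R^n\to\R$ is smooth and even, $\nabla^2V\geq\kappa\,\Id$ for some $\kappa>0$, and $\nabla V(z)=a_0z$ outside a compact set, for some constant $a_0$;
\item[(B)] $c:\R\to[0,\infty)$ is smooth, convex and non-decreasing, and $c'$ equals a constant $b>0$ on some ray $[q_0,\infty)$.
\end{itemize}
Put
$$d\mu=e^{-V}dz,\qquad\rho(q)=e^{-c(q)/2},\qquad R(q)=\frac12\int_q^\infty\rho(s)\,ds.$$
Since $c'$ is non-decreasing, $c'(q)R(q)\leq\frac12\int_q^\infty c'\rho=\rho(q)$. Also $R=\rho/b$ on $[q_0,\infty)$. Hence, for some constant $C$,
\begin{equation}\label{Rrho}
0\leq c'R\leq\rho\quad\text{and}\quad R\leq C\rho\qquad\text{on }[0,\infty).
\end{equation}

Adding zero components to $u$, we may assume that $m\geq n$. A map $u:\R^n\to\R^m$ will be called \emph{regular} if it is odd, smooth, bounded together with each of its derivatives, and $\sup\|Du\|_{op}<1$. Subscripts of functions denote partial derivatives, and repeated indices are summed. For a regular $u$ we set
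$$P=Du,\qquad G=(g_{ij})=\Id-P^TP,\qquad (g^{ij})=G^{-1},\qquad H=\Id-PP^T,$$
$$A=PG^{-1}=H^{-1}P,\qquad B=G^{-1}-\Id=A^TP,\qquad J=\sqrt{\det G},\qquad\varphi=-\log J.$$
The columns of $A$ are $A^i=g^{ij}u_j$, and $B^{ij}=\langle A^i,u_j\rangle$. For $y,y'\in\R^m$ we have
$$H^{-1}y=y+\langle A^i,y\rangle u_i,$$
and we write $\langle y,y'\rangle_*=\langle H^{-1}y,y'\rangle$, so that $|y|_*\geq|y|$. Looking at the singular values of $P$, we see that $B\geq0$ and
\begin{equation}\label{sv}
\|P\|^2\leq2\varphi\leq\tr B,
\end{equation}
where $\|P\|$ is the Hilbert--Schmidt norm. Next, let
$$q=|z|^2-|u|^2\geq0,\qquad\eta=\tfrac12\nabla q=z-P^Tu,\qquad\xi=u-Pz.$$
Then
\begin{equation}\label{eta}
P\eta=Hu-\xi,\qquad A\eta=u-H^{-1}\xi.
\end{equation}
The functions $\rho,R,c',c''$ are evaluated at $q$ unless another argument is shown. Thus $\nabla\rho=-c'\rho\,\eta$ and $\nabla R=-\rho\,\eta$. Finally, define
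$$L=g^{ij}\partial_i\partial_j-\langle\nabla V,\nabla\rangle,\qquad\dv Y=\partial_iY^i-V_iY^i,$$
$$N=Lu+c'\xi,\qquad Z(u)=\int\rho J\,d\mu.$$
Here $Z(u)$ is the left side of (\ref{graph-ineq}) for $w=e^{-V}$. All functions integrated against $\mu$ below grow at most polynomially, so integration by parts produces no boundary terms.

Let $\Gamma^k_{ij}=\langle A^k,u_{ij}\rangle$. Differentiating $g_{ij}=\delta_{ij}-\langle u_i,u_j\rangle$, we find
\begin{equation}\label{der}
\varphi_k=\langle A^i,u_{ik}\rangle,\qquad
\partial_kg^{ij}=g^{il}\Gamma^j_{lk}+g^{jl}\Gamma^i_{lk},\qquad
\partial_kA^i=g^{il}H^{-1}u_{lk}+\Gamma^i_{lk}A^l.
\end{equation}
Taking traces in the last two identities gives
\begin{equation}\label{divs}
\dv A=H^{-1}Lu+A\nabla\varphi,\qquad\dv B=A^TLu+G^{-1}\nabla\varphi.
\end{equation}

\begin{lemma}[the first variation]\label{first}
Let $u(\cdot,t)$ be a smooth family of regular maps, with bounds on $u$, on $G^{-1}$ and on all space and time derivatives which are locally uniform in $t$. Then
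$$\frac d{dt}Z(u)=\int\langle N,\partial_tu\rangle_*\,\rho J\,d\mu.$$
\end{lemma}

\begin{proof}
We have $\partial_t\rho=c'\rho\langle u,\partial_tu\rangle$ and $\partial_tJ=-J\langle A^i,\partial_tu_i\rangle$. Therefore
$$\frac d{dt}Z(u)=\int\big\langle c'\rho Ju+\dv(\rho JA),\partial_tu\big\rangle\,d\mu.$$
By (\ref{divs}), $\dv(\rho JA)=\rho J(H^{-1}Lu-c'A\eta)$. It remains to use (\ref{eta}).
\end{proof}

The squared norm of the second fundamental form of the graph of $u$ is
$$|\II|^2=g^{ik}g^{jl}\langle u_{ij},u_{kl}\rangle_*.$$

\begin{lemma}\label{bochner}
For every regular $u$,
$$L\varphi\geq\kappa\tr B+\langle A^i,\partial_iLu\rangle.$$
\end{lemma}

\begin{proof}
By (\ref{der}),
$$\varphi_{kl}=g^{ij}\langle u_{jl},u_{ik}\rangle_*+\Gamma^i_{jl}\Gamma^j_{ik}+\langle A^i,u_{ikl}\rangle$$
and
$$\partial_iLu=Lu_i+2g^{kl}\Gamma^j_{ki}u_{jl}-V_{ij}u_j.$$
Combining these, we get
$$L\varphi=|\II|^2-g^{kl}\Gamma^i_{jl}\Gamma^j_{ik}+\tr(B\nabla^2V)+\langle A^i,\partial_iLu\rangle.$$
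The third term is at least $\kappa\tr B$. To compare the first two, fix a point and choose orthonormal bases in which $u_i=\lambda_ie_i$ for each $i\leq n$, with $0\leq\lambda_i<1$. Put $\lambda_\alpha=0$ for $\alpha>n$. Without summation, let $s_\alpha=(1-\lambda_\alpha^2)^{-1/2}$ and $h^\alpha_{ij}=s_\alpha s_is_ju^\alpha_{ij}$. The Cauchy--Schwarz inequality gives
$$g^{kl}\Gamma^i_{jl}\Gamma^j_{ik}=\sum_{i,j,k}\lambda_i\lambda_jh^i_{jk}h^j_{ik}\leq\sum_{\alpha,j,k}(h^\alpha_{jk})^2=|\II|^2.\qedhere$$
\end{proof}

\section{An integral inequality via Bochner's method}

We shall integrate Lemma \ref{bochner} against $R\,d\mu$. This measure does not contain the volume element $J$, and as a result two terms $\rho\|P\|^2$ cancel exactly.

\begin{proposition}\label{key}
For every regular $u$,
\begin{equation}\label{key-ineq}
\kappa\int R\,\|Du\|^2\,d\mu\leq\int\Big(R\,|N|_*^2+2(\rho-c'R)\langle\xi,N\rangle_*-\rho\,\langle u,N\rangle\Big)\,d\mu.
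\end{equation}
In particular, $u=0$ is the only regular map with $N=0$.
\end{proposition}

\begin{proof}
From (\ref{divs}) and $G^{-1}=\Id+B$ we obtain
\begin{align*}
\dv(G^{-1}\nabla\varphi)&=L\varphi+\langle A\nabla\varphi,Lu\rangle+\langle G^{-1}\nabla\varphi,\nabla\varphi\rangle,\\
\dv(A^TLu)&=|Lu|_*^2+\langle A\nabla\varphi,Lu\rangle+\langle A^i,\partial_iLu\rangle.
\end{align*}
We subtract the second line from the first. Since $G^{-1}\nabla\varphi-A^TLu=\dv B-2A^TLu$, Lemma \ref{bochner} yields
$$\dv\big(\dv B-2A^TLu\big)\geq\kappa\tr B-|Lu|_*^2.$$
Multiply by $R$ and integrate by parts:
\begin{equation}\label{step1}
\kappa\int R\tr B\,d\mu\leq\int\Big(R|Lu|_*^2+2\langle A\nabla R,Lu\rangle+\tr(B\nabla^2R)\Big)\,d\mu.
\end{equation}
By (\ref{eta}), the middle term is
\begin{equation}\label{step2}
2\langle A\nabla R,Lu\rangle=2\rho\langle\xi,Lu\rangle_*-2\rho\langle u,Lu\rangle.
\end{equation}

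For the last term, note that
$$\partial_i\partial_jR=\rho\big(c'\eta_i\eta_j-g_{ij}+\langle u,u_{ij}\rangle\big),\qquad\tr(BG)=\|P\|^2,\qquad B^{ij}u_{ij}=Lu-\Delta_Vu,$$
where $\Delta_V=\Delta-\langle\nabla V,\nabla\rangle$. Hence
$$\tr(B\nabla^2R)=\rho\Big(c'\langle A\eta,P\eta\rangle-\|P\|^2+\langle u,Lu\rangle-\langle u,\Delta_Vu\rangle\Big).$$
One more integration by parts gives
$$-\int\rho\langle u,\Delta_Vu\rangle\,d\mu=\int\rho\big(\|P\|^2-c'\langle u,P\eta\rangle\big)\,d\mu.$$
Moreover, $\langle A\eta-u,P\eta\rangle=|\xi|_*^2-\langle u,\xi\rangle$ by (\ref{eta}). Consequently,
\begin{equation}\label{step3}
\int\tr(B\nabla^2R)\,d\mu=\int\rho\Big(\langle u,Lu\rangle+c'|\xi|_*^2-c'\langle u,\xi\rangle\Big)\,d\mu.
\end{equation}

By (\ref{step2}) and (\ref{step3}), the right side of (\ref{step1}) is the integral of
$$R|Lu|_*^2+2\rho\langle\xi,Lu\rangle_*+c'\rho|\xi|_*^2-\rho\langle u,N\rangle.$$
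After the substitution $Lu=N-c'\xi$, this expression becomes
$$R|N|_*^2+2(\rho-c'R)\langle\xi,N\rangle_*-\rho\langle u,N\rangle-c'(\rho-c'R)|\xi|_*^2.$$
Its last term is non-positive by (\ref{Rrho}). Together with (\ref{sv}), this proves (\ref{key-ineq}).
\end{proof}

\section{Estimates for the gradient flow}

We use the following form of the maximum principle.

\begin{lemma}\label{mp}
Let $\cD=\partial_t-a^{ij}\partial_i\partial_j+\langle\beta,\nabla\rangle$ on $\R^n\times[t_0,t_1]$, where $(a^{ij})\geq0$ is bounded and $\langle\beta,z\rangle\geq0$. Let $\psi$ be smooth and bounded above, and suppose that $\cD\psi\leq\alpha-\gamma\psi$ with constants $\alpha\geq0$, $\gamma>0$. Then
$$\psi(z,t)\leq\frac\alpha\gamma+e^{-\gamma(t-t_0)}\sup\psi_+(\cdot,t_0).$$
\end{lemma}

\begin{proof}
Denote the right side by $\ell(t)$. For $\varepsilon>0$ and $C=2\sup\tr(a^{ij})$, put $\chi=\psi-\ell-\varepsilon(|z|^2+C(t-t_0))$. Then $\cD\chi\leq-\gamma(\psi-\ell)\leq-\gamma\chi$. The function $\chi$ is non-positive at time $t_0$ and tends to $-\infty$ as $|z|\to\infty$. At a positive maximum we would have $\cD\chi\geq0$, which is impossible. So $\chi\leq0$, and we let $\varepsilon\to0$.
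\end{proof}

We also need one fact about mean curvature flow of $n$-dimensional spacelike submanifolds in the flat space of signature $(n,m)$. Along this flow,
\begin{equation}\label{simons}
\Big(\frac d{dt}-\Delta_M\Big)|\II|^2\leq-\frac2m|\II|^4,
\end{equation}
where $\Delta_M$ is the Laplacian of the submanifold; see Lambert and Lotay \cite{LL}. This comes from the usual Simons-type identity, whose quartic terms change sign when the normal directions are timelike.

For graphs, mean curvature flow is the system $\partial_tu=g^{ij}u_{ij}$. The coordinates $z_i$ are annihilated by $\frac d{dt}-\Delta_M$, so in the variables $(z,t)$ this operator is $\partial_t-g^{ij}\partial_i\partial_j$.

\begin{lemma}\label{ancient}
Let $u$ be a smooth solution of $\partial_tu=g^{ij}u_{ij}$ on $\R^n\times(-\infty,0]$, with $\sup\|Du\|_{op}<1$ and with $D^2u$ bounded. Then $D^2u=0$.
\end{lemma}

\begin{proof}
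The function $\psi=|\II|^2$ is bounded. By (\ref{simons}), for every $\varepsilon>0$,
$$(\partial_t-g^{ij}\partial_i\partial_j)\psi\leq\frac2m(\varepsilon^2-2\varepsilon\psi).$$
Lemma \ref{mp} with $t_0\to-\infty$ gives $\psi\leq\varepsilon/2$.
\end{proof}

\begin{proposition}\label{flow}
For every regular $u_0$, the system
\begin{equation}\label{pde}
\partial_tu=N=g^{ij}u_{ij}-Du\,(\nabla V+c'z)+c'u,\qquad u(\cdot,0)=u_0,
\end{equation}
has a smooth solution on $\R^n\times[0,\infty)$ consisting of regular maps. The solution and each of its derivatives are bounded on bounded time intervals, and $\varphi$ is bounded on all of $\R^n\times[0,\infty)$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Short-time existence.} Put $a=a_0+b$, $y=e^{-at}z$ and $u(z,t)=v(y,t)$. The system becomes
\begin{equation}\label{pde-v}
\partial_tv=e^{-2at}g^{ij}(e^{-at}Dv)\,v_{ij}+F,\qquad F=c'v-e^{-at}Dv\,(\nabla V+c'z-az).
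\end{equation}
If $v$ stays in a bounded set, then $c'=b$ and $\nabla V+c'z-az=0$ for $z$ outside a compact set. Thus $F$ is a smooth function of $(y,t,v,Dv)$, bounded with each of its derivatives as long as $(t,v,Dv)$ is bounded.

The principal part of (\ref{pde-v}) is one scalar operator acting on each component, and its coefficients involve only first derivatives of $v$. We may therefore freeze the coefficients and apply the scalar Schauder theory \cite[Chapter IV]{LSU} together with the contraction principle. This gives a unique short-time solution in the parabolic H\"older class $C^{2+\sigma,1+\sigma/2}$, $0<\sigma<1$. By the same estimates, each of its derivatives is bounded. The solution is odd, by uniqueness and the evenness of $V$.

Let $[0,T)$ be the maximal interval on which such a solution by regular maps exists. Suppose that $T<\infty$ and that $v$, $\varphi$ and $D^2v$ are bounded on $[0,T)$. Then (\ref{pde-v}) is uniformly parabolic and $\partial_tv$ is bounded. By interpolation, $Dv$ is Lipschitz in space and $\frac12$-H\"older in time. The Schauder estimates then bound $v$ in $C^{2+\sigma,1+\sigma/2}$, and the solution extends beyond $T$. So $T=\infty$ will follow from bounds on these three quantities.

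\smallskip
\textbf{Step 2. The size of $u$.} Let $\cD=\partial_t-L+c'\langle z,\nabla\rangle$. Since $\langle\nabla V,z\rangle\geq\kappa|z|^2$, Lemma \ref{mp} applies to $\cD$ on each compact subinterval of $[0,T)$. We have $\cD u=c'u$, and hence
$$\cD|u|^2=2c'|u|^2-2\tr B,\qquad\cD|z|^2=2c'|z|^2-2\tr B-2n+2\langle\nabla V,z\rangle.$$
Lemma \ref{mp}, applied to $e^{-3bt}|u|^2$, shows that $u$ is bounded on bounded time intervals.

To get a bound independent of time, choose $\theta\in(0,1)$ with $2b(1-\theta)=\theta\kappa$, and let $\psi=|u|^2-\theta|z|^2$. As $|u|\leq|z|$, we have $\psi\leq(1-\theta)|z|^2$. Therefore
$$\cD\psi\leq2c'\psi+2n-2\theta\kappa|z|^2\leq2n-\theta\kappa|z|^2\leq2n-\theta\kappa\psi.$$
So $\psi\leq C_1$, with $C_1$ independent of time. Where $c''\neq0$, we have $|z|^2\leq q_0+|u|^2$, and thus $(1-\theta)|u|^2\leq C_1+\theta q_0$. It follows that
\begin{equation}\label{C2}
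c''|u|^2\leq C_2\qquad\text{on }\R^n\times[0,T).
\end{equation}

\smallskip
\textbf{Step 3. The gradient.} We have $\partial_t\varphi=\langle A^i,\partial_iN\rangle$ and $\partial_i\xi=-z_ku_{ik}$. By (\ref{der}),
$$\partial_t\varphi=\langle A^i,\partial_iLu\rangle+2c''\langle A\eta,\xi\rangle-c'\langle z,\nabla\varphi\rangle.$$
By (\ref{eta}), $\langle A\eta,\xi\rangle=\langle u,\xi\rangle-|\xi|_*^2\leq|u|^2/4$. Since $c''\geq0$, Lemma \ref{bochner}, (\ref{sv}) and (\ref{C2}) give
$$\cD\varphi\leq\frac{C_2}2-2\kappa\varphi.$$
By Lemma \ref{mp}, $\varphi$ is bounded on $\R^n\times[0,T)$, whether or not $T$ is finite. Equivalently, $\|Du\|_{op}$ stays away from $1$.

\smallskip
\textbf{Step 4. The second derivatives.} Suppose that $T<\infty$ and that $D^2v$ is unbounded. Choose $(y_j,t_j)$ so that $M_j=|D^2v(y_j,t_j)|\to\infty$ and $|D^2v|\leq2M_j$ for $t\leq t_j$. Then $t_j\to T$. Consider
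$$v^{(j)}(y,t)=M_j\Big(v\big(y_j+M_j^{-1}y,\ t_j+M_j^{-2}t\big)-v(y_j,t_j)\Big),\qquad-M_j^2t_j\leq t\leq0.$$
These maps vanish at $(0,0)$, have uniformly bounded first and second space derivatives, and satisfy $|D^2v^{(j)}(0,0)|=1$. They solve the rescaled system (\ref{pde-v}), in which the lower order term is $F/M_j$.

As in Step 1, the coefficients are uniformly H\"older. By the interior Schauder estimates, a subsequence converges locally in $C^{2,1}$ on $\R^n\times(-\infty,0]$. The limit $\bar v$ solves (\ref{pde-v}) with $F=0$ and with $T$ in place of $t$ in the coefficients, and so it is smooth. Now $\bar u(z,t)=\bar v(e^{-aT}z,t)$ satisfies the assumptions of Lemma \ref{ancient}, while $D^2\bar u(0,0)\neq0$. This contradiction shows that $D^2v$ is bounded if $T<\infty$. By Step 1, $T=\infty$.
\end{proof}

\section{Proof of Theorem \ref{graph}}

\textbf{Step 1. Smooth weights and regular maps.} Let $w=e^{-V}$ and $\rho=e^{-c/2}$, with $V$ and $c$ as in (A) and (B). Let $u_0$ be regular, and let $u$ be the solution from Proposition \ref{flow}. By Lemma \ref{first},
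$$\frac d{dt}Z(u)=\int|N|_*^2\,\rho J\,d\mu\geq0.$$
We have $Z\leq\mu(\R^n)<\infty$, and $J=e^{-\varphi}$ is bounded below by a positive constant. Hence there are times $t_j\to\infty$ at which
$$\varepsilon_j^2:=\int\rho\,|N|_*^2\,d\mu\longrightarrow0.$$
The bound on $\varphi$ also gives $|u|+|\xi|_*\leq C|z|$, uniformly in time. Moreover, $R(q)\geq R(|z|^2)$. Proposition \ref{key}, (\ref{Rrho}) and the Cauchy--Schwarz inequality now yield
$$\kappa\int R(|z|^2)\,\|Du(z,t_j)\|^2\,d\mu\leq C'(\varepsilon_j^2+\varepsilon_j).$$
Thus $Du(\cdot,t_j)\to0$ in $L^2_{loc}$. The maps $u(\cdot,t_j)$ are $1$-Lipschitz and vanish at the origin, so they tend to $0$ locally uniformly. Using $J\leq1$ and dominated convergence, we conclude that
$$Z(u_0)\leq\lim_{j\to\infty}Z(u(\cdot,t_j))\leq\int\rho(|z|^2)\,d\mu.$$

\smallskip
\textbf{Step 2. Arbitrary maps.} Keep the same weights, and let $u$ be odd and $1$-Lipschitz. The map
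$$\pi_j(z)=\min\big(|z|,(2j-|z|)_+\big)\frac z{|z|},\qquad\pi_j(0)=0,$$
is odd, $1$-Lipschitz and compactly supported, and it is the identity on $jB_2^n$. Let $\omega_\delta$ be a standard radial mollifier supported in $\delta B_2^n$. The maps $(1-\frac1j)\,\omega_{1/j}*(u\circ\pi_j)$ are regular. They converge to $u$, and their derivatives converge to $Du$ almost everywhere. So (\ref{graph-ineq}) for $u$ follows from Step 1 and Fatou's lemma.

\smallskip
\textbf{Step 3. Arbitrary weights.} Both sides of (\ref{graph-ineq}) are linear in $\rho$ and in $w$, and the boundary of a convex set is a null set. By the layer cake formula and monotone convergence, it suffices to treat $\rho=1_{[0,r]}$ and $w=1_C$, where $C$ is compact, convex and symmetric.

Choose $c_j$ as in (B), with $c_j=0$ on $(-\infty,r]$ and $c_j'=j$ on $[r+\frac1j,\infty)$. Fix $M$ with $C\subset MB_2^n$, and set
$$V_j=\omega_{1/j^2}*\max\big(j\operatorname{dist}(\cdot,C),\ |\cdot|^2-M^2\big)+\frac{|\cdot|^2}j.$$
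These functions satisfy (A). We have $e^{-V_j}\to1_C$ and $e^{-c_j/2}\to1_{[0,r]}$ pointwise on $\R^n$ and $[0,\infty)$ respectively. Also $V_j\geq0$ and $c_j(s)\geq(s-r-1)_+$. Apply Step 2 to $V_j$ and $c_j$, and let $j\to\infty$, using Fatou's lemma on the left and dominated convergence on the right. This gives (\ref{graph-ineq}). \qed

\section{Proof of Theorem \ref{main}}

We begin with a matrix inequality.

\begin{lemma}\label{matrix}
Let $D_1,\dots,D_k$ be symmetric positive semidefinite matrices with $\sum_iD_i=k\,\Id$. Then
$$\det\Big(\Id-\frac1{k(k-1)}\sum_{i=1}^k(D_i-\Id)^2\Big)\geq\prod_{i=1}^k(\det D_i)^{2/k}.$$
\end{lemma}

\begin{proof}
Let $E_i=\frac1{k-1}\sum_{j\neq i}D_j=\frac1{k-1}(k\,\Id-D_i)$. This matrix is positive semidefinite and commutes with $D_i$, so $D_iE_i\geq0$. The matrix in the statement equals $\frac1k\sum_iD_iE_i$. Using the log-concavity of the determinant twice, we get
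$$\det\Big(\frac1k\sum_iD_iE_i\Big)\geq\prod_i(\det D_i\det E_i)^{1/k}\geq\prod_i(\det D_i)^{2/k}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By truncation, we may assume that the $f_i$ are bounded and compactly supported, and that $I_i=\int f_i>0$. Let $\mu_i$ be the probability measure with density $f_i/I_i$. By compactness, among the probability measures on $(\R^n)^k$ with marginals $\mu_1,\dots,\mu_k$ there is one, $\pi$, which maximizes $\int S\,d\pi$. Averaging it with its reflection, we may assume that $\pi$ is even.

\smallskip
\textbf{Step 1. The support of $\pi$ is the graph of a contraction.} Fix $i$. Under $\pi$, the joint law of $x_i$ and $\sum_{j\neq i}x_j$ maximizes the expected scalar product among all couplings of its two marginals. Otherwise we could glue a better coupling to the joint law of $(x_j)_{j\neq i}$ and increase $\int S\,d\pi$. Hence the set
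\begin{equation}\label{cm}
\Big\{\Big(x_i,\sum_{j\neq i}x_j\Big):\ x\in\operatorname{supp}\pi\Big\}
\end{equation}
is cyclically monotone; see \cite[Chapter 2]{Vil}. Summing the monotonicity inequalities over $i$, we get $S(x-x')\geq0$ for all $x,x'\in\operatorname{supp}\pi$. With $\bar x=\frac1k\sum_ix_i$, we have the identity
\begin{equation}\label{S}
S(x)=|\bar x|^2-\frac1{k(k-1)}\sum_{i=1}^k|x_i-\bar x|^2.
\end{equation}
Applied to $x-x'$, it shows that $x\mapsto\bar x$ is injective on $\operatorname{supp}\pi$. Let $\Omega$ be the image, which is compact and symmetric, and let $z\mapsto(T_1z,\dots,T_kz)$ be the inverse map. By (\ref{S}) again,
$$u(z)=\frac{(T_1z-z,\dots,T_kz-z)}{\sqrt{k(k-1)}}\in\R^{nk}$$
is $1$-Lipschitz on $\Omega$, and it is odd. Extend $u$ to $\R^n$ by Kirszbraun's theorem, and replace the extension by its odd part. Then $u$ is odd and $1$-Lipschitz on $\R^n$, and
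\begin{equation}\label{Sq}
S(T_1z,\dots,T_kz)=|z|^2-|u(z)|^2\geq0,\qquad z\in\Omega.
\end{equation}

\smallskip
\textbf{Step 2. Change of variables.} Let $\nu$ be the law of $\bar x$ under $\pi$. Each $T_i$ is Lipschitz and pushes $\nu$ forward to $\mu_i$. Lipschitz maps send null sets to null sets, so $\nu$ has a density, which we call $p$.

Adding $x_i$ to the second entry in (\ref{cm}) preserves cyclical monotonicity. So the graph of $T_i$ is cyclically monotone and bounded. By Rockafellar's theorem, it lies in the subdifferential of a convex function $\Phi_i:\R^n\to\R$. Let $D_i\geq0$ be the Alexandrov Hessian of $\Phi_i$. The change of variables theorem of McCann \cite[Theorem 4.4]{McC}, for gradients of convex functions between absolutely continuous measures, gives
\begin{equation}\label{MA}
I_i\,p(z)=f_i(T_iz)\det D_i(z)\qquad\text{for $\nu$-almost every }z.
\end{equation}
Almost every point of $\Omega$ is a density point at which $u$ is differentiable and every $\Phi_i$ is twice differentiable. At such a point, $D_i$ is the derivative of $T_i$ along $\Omega$. Therefore
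$$\sum_iD_i=k\,\Id,\qquad Du^TDu=\frac1{k(k-1)}\sum_i(D_i-\Id)^2.$$
Take the geometric mean of the equations (\ref{MA}). By (\ref{hyp}), (\ref{Sq}) and Lemma \ref{matrix},
\begin{equation}\label{point}
\Big(\prod_iI_i\Big)^{1/k}p(z)\leq\rho\big(|z|^2-|u|^2\big)\,w(z)\sqrt{\det(\Id-Du^TDu)}
\end{equation}
almost everywhere on $\{p>0\}$, and trivially elsewhere. Integrating (\ref{point}) and applying Theorem \ref{graph} completes the proof.
\end{proof}

\section{Proof of Corollary \ref{cor} and Theorem \ref{thm-ce}}

By Borell's theorem, $\mu$ has an even log-concave density $w$ on a linear subspace. Our hypotheses persist under restriction to a subspace, so we may assume that this subspace is $\R^n$. Note that $\prod_iw(x_i)^{1/k}\leq w(\bar x)$.

For part (1) of Corollary \ref{cor}, apply Theorem \ref{main} to the functions $f_iw$. For part (2), apply it to the functions $1_{K_i}w$, with the profile $1_{[0,1]}$ and the weight $1_{(K_1+\dots+K_k)/k}\,w$. Inequality (\ref{ce}) follows from part (2) with $k=2$, $K_1=K$ and $K_2=K^\circ$.

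Next, let $w=e^{-V}$ with $V$ strictly convex, and suppose that equality holds in (\ref{ce}). Run the argument of Section 6 with $f_1=1_Kw$, $f_2=1_{K^\circ}w$, the profile $1_{[0,1]}$ and the weight $w$. Then (\ref{point}) must be an equality almost everywhere. On $\{p>0\}$ all the factors are positive, so (\ref{hyp}) is an equality at $(T_1z,T_2z)$ for $\nu$-almost every $z$. Strict convexity forces $T_1=T_2$ there. Hence $\mu_1=\mu_2$, that is, $K=K^\circ$, and so $K=B_2^n$. This proves Theorem \ref{thm-ce}.

For part (3), let $C$ be the unit ball of the norm. Given $a,b\in\R$, apply (\ref{ce}) to the body $e^{(b-a)/2}K$ and to Lebesgue measure restricted to $e^{(a+b)/2}C$. After rescaling, this reads
$$|K\cap e^aC|\,|K^\circ\cap e^bC|\leq|B_2^n\cap e^{(a+b)/2}C|^2.$$
Since $\int_K\|x\|^{-s}dx=s\int_\R|K\cap e^aC|\,e^{-sa}\,da$, the one-dimensional Pr\'ekopa--Leindler inequality gives the claim. \qed

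\begin{remark}
By a linear change of variables, part (2) of Corollary \ref{cor} gives $\mu(K)\mu(L)\leq\mu(E_Q\cap\frac{K+L}2)^2$ for all symmetric convex bodies $K,L$ and every positive definite $Q$, where
$$E_Q=\Big\{z:\ \langle Qz,z\rangle\leq\max_{x\in K,\,y\in L}\langle Qx,y\rangle\Big\}.$$
The body in (\ref{logbm}) is the intersection of the sets $E_Q$ over all $Q\geq0$ of rank one. We do not know whether the inequality holds for the intersection over all $Q\geq0$.
\end{remark}

\end{document}
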